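\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[thm]{Remarks}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ev}{ev}
\def\ber{\mathfrak b}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\Lie{\mathbb L}
\def\cA{\mathcal A}
\def\cI{\mathcal I}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\ov{\overline}

\begin{document}
\title[The Berstein--\v Svarc theorem in arbitrary codimension]
{On the Berstein--\v Svarc theorem in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Berstein class of a connected complex $X$ lifts to a class $\beta_X$ with coefficients in the reduced chain complex of the loop space. We show that its powers compute the Lusternik--Schnirelmann category modulo torsion, with no hypothesis on the dimension or on the fundamental group.

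\smallskip\noindent{\bf Theorem.} {\em For $n\ge2$, the fiberwise rationalization of the $n$th Ganea fibration of $X$ has a section if and only if $\beta_X^{n+1}=0$ over $\Q$. If $n\ge 3$ and $\dim X\le n+2p-3$ for a prime $p$, the same holds when only the primes less than $p$ are inverted.}

\smallskip\noindent This unifies the theorem of Berstein and \v Svarc with the theorem of Hess on simply connected rational spaces. The dimension bound is sharp for $n\ge4$. As an application, Rudyak's conjecture on maps of degree one holds modulo torsion for all closed oriented manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The category $\cat f$ of a map $f:Y\to X$ is the least $n$ such that $Y$ is covered by $n+1$ open sets on which $f$ is null-homotopic, and $\cat X$ is the category of the identity. Throughout, $X$ is a connected $CW$-complex with base point $x_0$ and fundamental group $\pi$, and $R$ is a subring of $\Q$. We write $C(K)$ for the chain complex of a space $K$ with coefficients in $R$, and $\wt C(K)$ for the kernel of the augmentation $C(K)\to R$.

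Let $I(\pi)$ be the augmentation ideal of $\Z[\pi]$, and let $\ber_X\in H^1(X;I(\pi))$ be the Berstein class. The next result is due to Berstein~\cite{Ber} and \v Svarc~\cite{Sv} for $n\ge2$, and to Dranishnikov and Rudyak~\cite{DR} for $n=1$.

\begin{thm}\label{t:BS}
If $\dim X\le n+1$, then $\cat X\le n$ if and only if $\ber_X^{n+1}=0$.
\end{thm}

The category is known to be a homological invariant in two other situations. For aspherical $X$ it equals the cohomological dimension $\cd\pi$ \cite{EG,St,Sw}. For a simply connected rational space of finite type, Hess~\cite{Hes} proved that it equals the module category of Halperin and Lemaire~\cite{HL}. Her proof uses Sullivan models. Such models have been studied for non-simply connected spaces too~\cite{FHT}, but of the group $\pi$ they see only the Malcev completion. In this paper we prove a theorem of this kind for every fundamental group.

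Two definitions are needed. First, $\ber_X$ ignores the higher homotopy groups, so we refine it. Let $E_x$ be the space of paths from $x_0$ to $x$. The complexes $\cI_x=\wt C(E_x)$ form a local system of chain complexes on $X$, and the exact sequence $0\to\cI_x\to C(E_x)\to R\to0$ gives a class
\[
\beta=\beta_X=\delta(1)\in H^1(X;\cI).
\]
We denote by $h_R(X)$ the least $n$ with $\beta^{n+1}=0$ in $H^{n+1}(X;\cI^{\otimes(n+1)})$. For simply connected $X$ of finite type, $h_\Q(X)$ is the module category; compare \cite{SS}.

Second, we localize the category without touching the fundamental group. Put
\[
\cat_RX=\min\{\cat f\mid f:Y\to X\text{ has $R$-acyclic homotopy fiber}\}.
\]
For $n\ge2$, the inequality $\cat_RX\le n$ means that the fiberwise $R$-localization of the $n$th Ganea fibration has a section (Corollary~\ref{c:catR}). So $\cat_R$ is an invariant of the type studied by Scheerer, Stanley and Tanr\'e~\cite{SST}. For $R=\Z$ and $n\ge 2$ the inequality says that $\cat X\le n$. For simply connected $X$, the number $\cat_RX$ is the category of the localization $X_R$. In general, $h_R(X)\le\cat_RX\le\cat X$.

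\begin{thm}\label{t:main}
Let $n\ge2$, and let $p$ be the least prime that is not invertible in $R$, with $p=\infty$ for $R=\Q$. Suppose that $\dim X\le n+2p-3$ if $n\ge3$, and that $\dim X\le p$ if $n=2$. Then
\[
\cat_RX\le n\quad\text{if and only if}\quad\beta_X^{n+1}=0\text{ over }R.
\]
\end{thm}

For $R=\Z$ and $n\ge3$ this is Theorem~\ref{t:BS}. For $R=\Q$ there is no hypothesis on $X$, and, together with the elementary cases $n\le1$ (Theorem~\ref{t:rational}), it contains the theorem of Hess. For $n\ge4$ the bound $n+2p-3$ cannot be improved (Proposition~\ref{p:sharp}).

The theorem has consequences for the ordinary category. For a finite complex, the only obstructions to $\cat X\le n$ are $\beta^{n+1}$ and local obstructions at an explicit finite set of primes (Theorem~\ref{t:integral}). If the higher homotopy groups of $X$ are $\Q$-vector spaces, then $\cat X\le\max\{\cd\pi,h_\Q(X)\}$, with equality whenever $\cd\pi$ is attained over a finite field (Theorem~\ref{t:almost}). Finally, Rudyak's conjecture (see \cite{Ru,CLOT}) asserts that a map of degree one between closed oriented manifolds cannot raise the category. We prove this for $\cat_\Q$ (Theorem~\ref{t:degree}).

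The proof of Theorem~\ref{t:main} uses no algebraic models. From the equality $\beta^{n+1}=0$ we construct a homotopy-theoretic vertical vector field on the Ganea fibration. On each fiber it behaves like the Euler derivation of a free Lie algebra, which multiplies a bracket of length $w$ by $w$. Its zero locus therefore has contractible fibers in the relevant range, and this gives the section. The Euler derivation is the infinitesimal form of the positive weights of~\cite{BMSS}.

\section{The chain-level Berstein class}

We work homotopy-invariantly. A \emph{family} of spaces, pointed spaces or $R$-complexes over a space $B$ is a functor from the fundamental $\infty$-groupoid of $B$ to the corresponding $\infty$-category~\cite{Lu}. Thus a family of spaces is a fibration, and a family of complexes over a connected $B$ is a differential graded $C(\Omega B)$-module. Homotopy functors can be applied fiberwise. Families and their sections can be glued over a homotopy pushout of bases. For a family of complexes $\cN$, the group $H^k(B;\cN)$ consists of the homotopy classes of sections of $\cN[k]$.

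Let $E\to X$ be the path fibration, with fibers $E_x$ and contractible total space. The $n$th Ganea fibration $q_n:J_n\to X$ is the fiberwise join of $n+1$ copies of $E$. A map to $X$ has category at most $n$ if and only if it lifts to $J_n$, see \cite{Sv,CLOT}. By construction, $J_n$ is the homotopy pushout
\begin{equation}\label{e:push}
J_n=J_{n-1}\cup_{B_n}E,\qquad B_n=J_{n-1}\times_XE.
\end{equation}
When $n$ is fixed, we write $F_x$ for the fibers of $q_n$, and $F=F_{x_0}$. We have $F\simeq\Sigma^n(\Omega X)^{\wedge(n+1)}$, so $F$ is $(n-1)$-connected. A \emph{homological section} of $q_n$ is a right inverse $\eta$ of the map of families $C(F_x)\to R$.

\begin{prop}\label{p:homsec}
The fibration $q_n$ has a homological section if and only if $\beta^{n+1}=0$. If $f:Y\to X$ has category at most $n$, then $f^*\beta^{n+1}=0$.
\end{prop}

\begin{proof}
Let $SK$ denote the cofiber of $K_+\to S^0$. Then $S(K*K')\simeq SK\wedge SK'$, naturally and under $S^0$. On reduced chains, $S^0\to SE_x$ induces $\beta:R\to\cI[1]$. So there is a cofiber sequence of families
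\[
C(F_x)\longrightarrow R\longrightarrow(\cI_x[1])^{\otimes(n+1)}
\]
whose second map is $\pm\beta^{n+1}$. This proves the first claim. A lift of $f$ to $J_n$ splits the pullback of the first map, which proves the second.
\end{proof}

The class $\beta$ is natural: a map $f:X'\to X$ induces a map of coefficients that takes $\beta_{X'}$ to $f^*\beta_X$. For $R=\Z$, the map $\cI\to H_0(\cI)=I(\pi)$ takes $\beta$ to $\ber$, because $\ber=\delta(1)$ \cite[Section~2]{DR}. The fiber of $\cI^{\otimes(n+1)}\to I(\pi)^{\otimes(n+1)}$ has homology in positive degrees only. Hence, if $\dim X\le n+1$, the equalities $\beta^{n+1}=0$ and $\ber^{n+1}=0$ are equivalent.

\begin{lem}\label{l:descent}
Suppose that $Y\to B$ has $R$-acyclic homotopy fibers. Let $\cN$ be a family over $B$ of $R$-complexes, or of simply connected $R$-local spaces. Then pullback is an equivalence from the sections of $\cN$ over $B$ to its sections over $Y$.
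\end{lem}

\begin{proof}
If $K$ is $R$-acyclic and $N$ is a fiber of $\cN$, then $N\to\operatorname{Map}(K,N)$ is an equivalence. Apply this over each point of $B$.
\end{proof}

For $n\ge2$, let $\ov J\to X$ be the fiberwise $R$-localization of $q_n$, with fibers $\ov F_x$. The homotopy fiber of $J_n\to\ov J$ is that of $F\to\ov F$. It is a connected simple space whose homotopy groups vanish after tensoring with $R$, so it is $R$-acyclic.

\begin{cor}\label{c:catR}
We have $h_R(X)\le\cat_RX$. For $n\ge2$, we have $\cat_RX\le n$ if and only if $\ov J\to X$ has a section.
\end{cor}

\begin{proof}
Let $f:Y\to X$ have $R$-acyclic homotopy fiber and lift to $J_n$. By Proposition~\ref{p:homsec} and Lemma~\ref{l:descent}, $\beta^{n+1}=0$. If $n\ge2$, the same lemma shows that the lift $Y\to\ov J$ descends to $X$. Conversely, the pullback of $J_n\to\ov J$ along a section is such a map $f$.
\end{proof}

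\section{A vector field on the Ganea fibration}

For $y\in J_n$ lying over $x$, let $P_n(y)$ be the space $F_x$ with base point $y$. This is a family of pointed spaces over $J_n$. We call a family of pointed spaces a \emph{suspension} if it is equivalent to $S^1\wedge A$ for some family $A$ of pointed spaces.

\begin{lem}\label{l:glue}
Let $P$ and $Q$ be families of pointed spaces over a homotopy pushout $B_1\cup_{B_0}B_2$. If $P$ is a suspension over $B_1$ and $Q$ is a suspension over $B_2$, then $P\wedge Q$ is a suspension.
\end{lem}

\begin{proof}
This is a form of the Eckmann--Hilton argument. Write $P=S^1\wedge A_1$ over $B_1$ and $Q=S^1\wedge A_2$ over $B_2$. Then $P\wedge Q$ is the suspension of $A_1\wedge Q$ over $B_1$, and of $P\wedge A_2$ over $B_2$. Over $B_0$, both $A_1\wedge Q$ and $P\wedge A_2$ are identified with $S^1\wedge A_1\wedge A_2$. The two resulting identifications of $P\wedge Q$ with $S^1\wedge S^1\wedge A_1\wedge A_2$ differ by the transposition of the circles.

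Let $r$ be a reflection of $S^1$. Glue $A_1\wedge Q$ to $P\wedge A_2$ along $r\wedge1\wedge1$, and call the result $A$. A fixed pointed homotopy from $1\wedge r$ to the transposition of $S^1\wedge S^1$ identifies the gluing maps of $S^1\wedge A$ and of $P\wedge Q$.
\end{proof}

\begin{prop}\label{p:susp}
For $n\ge1$, the family $P_n$ is a suspension over $J_{n-1}$.
\end{prop}

\begin{proof}
If $K$ is pointed, there is a natural pointed equivalence $K*K'\simeq K\wedge SK'$. Hence $P_n\simeq P_{n-1}\wedge SE_x$ over $J_{n-1}$. If $K'$ is pointed, then $SK'\simeq S^1\wedge K'$ naturally. A point of $E$ over $x$ is a base point for $E_x$, so the family $SE_x$ becomes a suspension over $E$. Since $J_0=E$, this settles the case $n=1$.

For $n\ge2$, use $J_{n-1}=J_{n-2}\cup_{B_{n-1}}E$. The family $P_{n-1}$ is a suspension over $J_{n-2}$ by induction, and $SE_x$ is a suspension over $E$. Now apply Lemma~\ref{l:glue}.
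\end{proof}

Let $n\ge2$. For $y\in\ov J$ lying over $x$, put
\[
\cM(y)=\wt C(\ov F_x),\qquad
\cA(y)=\wt C(\Sigma\Omega_y\ov F_x)=\wt C(\Omega_y\ov F_x)[1],
\]
where $\Omega_y$ denotes the loops based at $y$. Evaluation of loops gives a map of families $\ev:\cA\to\cM$. A homological section $\eta$ determines the section
\[
v(y)=[y]-\eta(x)
\]
of $\cM$ over $\ov J$. Our vector field is a lift of $v$ to $\cA$.

\begin{prop}\label{p:field}
There is a section $\theta$ of $\cA$ over $\ov J$ with $\ev\circ\,\theta\simeq v$.
\end{prop}

\begin{proof}
By Lemma~\ref{l:descent} we may work over $J_n$. Since $E$ is contractible and $\wt H_0(\ov F)=0$, the class of $v$ comes from $H^0(J_n,E;\cM)$. By \eqref{e:push}, the map
\[
\ev_*:H^0(J_n,E;\cA)\to H^0(J_n,E;\cM)
\]
is identified with the corresponding map for the pair $(J_{n-1},B_n)$. So it suffices to show that $\ev$ has a right inverse over $J_{n-1}$. There $P_n=\Sigma A$ by Proposition~\ref{p:susp}, and the unit $A\to\Omega\Sigma A$ gives the right inverse
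\[
\cM\simeq\wt C(\Sigma A)\to\wt C(\Sigma\Omega\Sigma A)\to\cA.\qedhere
\]
\end{proof}

\section{The zeros of the vector field}

In this section $n\ge2$. With $p$ as in Theorem~\ref{t:main}, put $e=n+2p-3$ if $n\ge3$, and $e=p$ if $n=2$. In both cases
\begin{equation}\label{e:range}
e\le n+2p-3\quad\text{and}\quad e\le p(n-1).
\end{equation}
If $R=\Q$, then $e=\infty$ and all truncations below are to be omitted.

We first cut out of $\wt C(\Omega Y)$ a natural summand whose homology is $\pi_*(\Omega Y)$. Let $\psi^m$ be the endomorphism of $\wt C(\Omega Y)$ induced by $\gamma\mapsto\gamma^m$. Suppose that $Y$ is an $n$-fold suspension. Take homology with coefficients in an $R$-algebra that is a field, or in $R$ if $Y$ is a wedge of spheres. By the Bott--Samelson theorem, $H_*(\Omega Y)$ is the tensor algebra $T(V)$ on primitive generators $V=\wt H_{*+1}(Y)$, and $\psi^m$ acts as the $m$th convolution power of the identity.

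If $w<p$, then $w!$ is invertible, and the Eulerian idempotents \cite[Chapter~3]{Re}, acting with the Koszul signs, decompose the part of weight $w$:
\begin{equation}\label{e:euler}
V^{\otimes w}=\bigoplus_{j=1}^wT^{w,j},\qquad
\psi^m=m^j\text{ on }T^{w,j},\qquad T^{w,1}=\Lie^w(V).
\end{equation}
Here $\Lie^w(V)$ is the span of the brackets of length $w$. By \eqref{e:range}, only weights $w<p$ occur in degrees at most $e-1$.

If $p=\infty$, put $\eps=\psi^2/2$. Otherwise put $\eps=\sum_{m=1}^{p-1}a_m\psi^m$, where the $a_m\in R$ are chosen so that $\sum a_mm^j$ is $1$ for $j=1$ and is $0$ for $1<j<p$. This is possible because the Vandermonde determinant involves only primes less than $p$. In either case $\eps$ acts on $T^{w,1}$ as the identity, and $\eps-1$ acts on each of the other summands in \eqref{e:euler} as a unit of $R$.

For every pointed $Y$, the truncation $N(Y)=\tau_{\le e-1}\wt C(\Omega Y)$ is naturally a complex over the polynomial ring $R[\eps]$. Let $\Lambda(Y)$ be obtained from $N(Y)$ by inverting all polynomials $g(\eps)$ with $g(1)=1$, and let $\Lambda'(Y)$ be obtained by inverting $\eps-1$. Denote the natural map $N(Y)\to\Lambda(Y)$ by $\lambda$. The following is a version, in a range of degrees, of the Cartan--Serre theorem.

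\begin{lem}\label{l:hur}
{\rm(i)} The map $N(\ov F)\to\Lambda(\ov F)\oplus\Lambda'(\ov F)$ is an equivalence.

{\rm(ii)} For $k\le e-2$, the Hurewicz homomorphism maps $\pi_k(\Omega\ov F)$ isomorphically onto the summand $H_k\Lambda(\ov F)$.
\end{lem}

\begin{proof}
We may replace $\ov F$ by $F$ and tensor the homotopy groups with $R$. First let $Y$ be a wedge of $n$-spheres. By \eqref{e:euler}, for each $k\le e-1$ there is a polynomial $g$ with $g(1)=1$ such that $(\eps-1)g(\eps)$ annihilates $\wt H_t(\Omega Y)$ for all $t\le k$. Moreover, $H_k\Lambda(Y)$ is the part of degree $k$ of $\Lie(V)=\bigoplus_w\Lie^w(V)$.

By the Hilton--Milnor theorem and Serre's theorem on the first torsion in the homotopy groups of spheres (see \cite{Nei}), for $k+1<n+2p-3$ the module $\pi_k(\Omega Y)\otimes R$ is free on the basic Samelson products and the self-products of those of odd degree. In weights less than $p$, their Hurewicz images form a basis of $\Lie(V)$. So $\pi_k(\Omega Y)\otimes R\to H_k\Lambda(Y)$ is an isomorphism for $k\le e-2$.

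Now write $\Omega X$ as the realization of a pointed simplicial set $\Phi_\bullet$. Then $F$ is the realization of the simplicial space $Y_s=\Phi_s^{*(n+1)}$, whose terms are wedges of $n$-spheres. The $Y_s$ are simply connected, so $\Omega F$ is the realization of the connected spaces $\Omega Y_s$, and we have first quadrant spectral sequences \cite[Appendix~B]{BF}
\[
\pi_t(\Omega Y_s)\otimes R\Rightarrow\pi_{s+t}(\Omega F)\otimes R,\qquad
\wt H_t(\Omega Y_s)\Rightarrow\wt H_{s+t}(\Omega F).
\]
The second shows that $H_kN(F)$ is annihilated by a power of $(\eps-1)g(\eps)$. The two factors generate the unit ideal, and (i) follows.

Localize the second spectral sequence as in the definition of $\Lambda$. The Hurewicz map is then an isomorphism on $E^1_{s,t}$ for $t\le e-2$, hence on the abutments in degrees at most $e-2$. Finally, $\psi^m$ multiplies spherical classes by $m$. So $\eps$ fixes them, and their component in $\Lambda'$ is zero.
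\end{proof}

Assume that $\beta^{n+1}=0$, and take $\theta$ from Proposition~\ref{p:field}. We linearize $\theta$ on the fiber $\ov F$. The null-homotopies of $\theta(y)$ form a torsor under the connected group $\Omega^\infty\wt C(\Omega_y\ov F)$, and these torsors form a family over $\ov F$. Choose a base point $y_0$ and a null-homotopy $z$ of $\theta(y_0)$. Transport of $z$ along loops defines a pointed map
\[
\kappa:\Omega\ov F\to\Omega^\infty\wt C(\Omega\ov F),\qquad
\kappa(\gamma)=\gamma z-z.
\]
Since $\gamma\gamma'z-z=(\gamma z-z)+\gamma(\gamma'z-z)$, there is a homotopy
\begin{equation}\label{e:crossed}
\kappa(\gamma\gamma')\simeq\kappa(\gamma)+\gamma\cdot\kappa(\gamma')
\end{equation}
of maps on $\Omega\ov F\times\Omega\ov F$. The dot is the monodromy of the family $\wt C(\Omega_y\ov F)$, which is conjugation of loops. We also write $\kappa$ for the adjoint chain endomorphism of $\wt C(\Omega\ov F)$, and for its truncation. Let $\iota:\Lambda(\ov F)\to N(\ov F)$ be the inclusion given by Lemma~\ref{l:hur}, and put $D=\lambda\kappa\iota$.

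\begin{lem}\label{l:invert}
The map $D$ induces an automorphism of $H_k\Lambda(\ov F)$ for $k\le e-2$.
\end{lem}

\begin{proof}
Take coefficients in $\Q$, or in $\F_\ell$ for a prime $\ell$ not invertible in $R$. Then $H_*(\Omega\ov F)=T(V)$. Under conjugation, a primitive element $a$ acts as $[a,-]$. So \eqref{e:crossed} gives $\kappa(ab)=[a,\kappa b]$ for primitive $a$ and $b$, and therefore
\begin{equation}\label{e:der}
\kappa[a,b]=[\kappa a,b]+[a,\kappa b].
\end{equation}

The construction of $\kappa$ is natural in the family and its section. Apply it to the section $v(y)=[y]-\eta(x_0)$ of the family $\cM$, which is constant over $\ov F$. The resulting map sends $\gamma$ to the loop $t\mapsto[\gamma(t)]-[y_0]$ in $\Omega^\infty\wt C(\ov F)$, provided that null-homotopies are directed away from $0$. Its adjoint is the homology suspension
\[
\sigma=\ev[-1]:\wt C(\Omega\ov F)\to\wt C(\ov F)[-1].
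\]
Since $\ev\circ\,\theta\simeq v$, we get $\sigma\kappa\simeq\sigma$. On homology, $\sigma$ is the projection onto $V$. Hence $\kappa a\equiv a$ modulo weights greater than $1$, for $a\in V$. By \eqref{e:der} and induction,
\[
\kappa a\equiv wa\ \text{ modulo weights greater than $w$,}\qquad a\in\Lie^w(V).
\]
In degrees at most $e-1$, the homology of $\Lambda(\ov F)$ with our coefficients is $\Lie(V)$, and $\lambda$ preserves weights. So $D$ is triangular there, and its diagonal entries are the weights.

Now fix $k\le e-2$, and let $H=H_k\Lambda(\ov F)$ with coefficients in $R$. Put $u(t)=\prod(t-w)$, where $1\le w\le\min\{k+1,p-1\}$. Then $u(D)$ vanishes on $H\otimes\Q$. It also vanishes on $H_{k+1}(\Lambda(\ov F);\F_\ell)$, and hence on its quotient $\{a\in H\mid\ell a=0\}$. It follows that every element of $H$ is killed by a power of $u(D)$. Since $u(0)$ is a unit of $R$, the map $D$ is bijective on $H$.
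\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Corollary~\ref{c:catR}, it remains to construct a section of $\ov J\to X$ when $\beta^{n+1}=0$ and $\dim X\le e$. Let $Z\to\ov J$ be the fibration whose fiber over $y$ is the space of null-homotopies of the image of $\theta(y)$ in
\[
\bigl(\tau_{\le e-2}\Lambda(\ov F_x,y)\bigr)[1].
\]
The fiber $Z_0$ of the composite $Z\to X$ fits into a fibration
\[
\Omega^\infty\tau_{\le e-2}\Lambda(\ov F)\longrightarrow Z_0\longrightarrow\ov F.
\]
By the definition of $\kappa$, for $k\le e-2$ the boundary homomorphism
\[
\pi_{k+1}(\ov F)=\pi_k(\Omega\ov F)\to H_k\Lambda(\ov F)
\]
is the Hurewicz homomorphism followed by $\lambda\kappa$. It is an isomorphism by Lemmas~\ref{l:hur} and~\ref{l:invert}. The fiber of $Z_0\to\ov F$ has no homotopy in degree $e-1$. So the exact sequence shows that $Z_0$ is $(e-1)$-connected, and weakly contractible if $e=\infty$. Thus $Z\to X$ has a section, and so does $\ov J\to X$.
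\end{proof}

The dimension bound comes from the first $p$-torsion in the stable homotopy of spheres, and it is necessary. Examples of a similar nature appear in the work of Iwase~\cite{Iw} and Bolotov~\cite{Bo}.

\begin{prop}\label{p:sharp}
For every prime $p$ and every $n\ge4$, there is a finite complex $X$ of dimension $n+2p-2$ with $\beta_X^{n+1}=0$ over $\Z$ and $\cat_{\Z_{(p)}}X>n$.
\end{prop}

\begin{proof}
Let $T'$ be the $n$-skeleton of the torus $T^{n+1}$. The attaching map $\omega:S^n\to T'$ of the top cell is stably trivial. Choose $\alpha\in\pi_{n+2p-4}(S^{n-1})$ whose stable class has order $p$, and let $K$ be its mapping cone. Put
\[
X=T'\cup_{S^n}\Sigma K=T'\cup_{\omega\circ\Sigma\alpha}e^{n+2p-2}.
\]
Both $T'$ and $\Sigma K$ have category at most $n$, so $q_n$ has a homological section over each of them. Over $S^n$ these differ by a class in $H^0(S^n;\wt C(F_x))$, which vanishes at the base point. For any family $\cN$ over a suspension $\Sigma L$, the group $H^0(\Sigma L,*;\cN)$ is naturally the group of homotopy classes of maps from $\wt C(L)[1]$ to a fiber of $\cN$. Since $\wt C(S^{n-1})$ is a summand of $\wt C(K)$, the difference extends over $\Sigma K$. So the two homological sections can be adjusted and glued, and $\beta^{n+1}=0$.

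The inclusion of $T'$ extends to a map $X\to T^{n+1}$ that induces $\Sigma^2\alpha$ on the quotients by $T'$. The top cell of $X$ splits off stably. Hence the product of the $n+1$ coordinates $X\to S^1$ is nonzero in $p$-local stable cohomotopy. It remains nonzero after pullback along a $\Z_{(p)}$-homology equivalence, but it is killed by every map of category at most $n$.
\end{proof}

\section{Applications to the category of complexes}

We begin by completing the rational case. For a related result on co-$H$-spaces, see Henn~\cite{Hen}.

\begin{thm}\label{t:rational}
If $\pi$ is free (possibly trivial), then $\cat_\Q X=h_\Q(X)$. Otherwise $\cat_\Q X=\max\{2,h_\Q(X)\}$.
\end{thm}

\begin{proof}
By Theorem~\ref{t:main}, $h_\Q(X)\le\cat_\Q X\le\max\{2,h_\Q(X)\}$. Suppose that $f:Y\to X$ has $\Q$-acyclic homotopy fiber and lifts to $J_1\simeq\Sigma\Omega X$. Then $\pi_1(Y)\to\pi$ is onto, and its kernel has trivial first rational homology. So the kernel maps trivially to the free group $\pi_1(J_1)$. Hence $\pi$ embeds in $\pi_1(J_1)$ and is free. This proves the second claim.

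Now let $\pi$ be free and $h_\Q(X)\le1$. The space $J_1$ is a wedge of circles and simply connected suspensions. So, for $k\ge2$, the $k$th rational homology of its covering induced from $\wt X$ is a free $\Q[\pi]$-module spanned by spherical classes. A homological section makes $H_k(\wt X;\Q)$ a retract of this module. Thus $H_k(\wt X;\Q)$ is spanned by spherical classes, and it is free because $\Q[\pi]$ is a free ideal ring~\cite{Coh}.

Choosing bases, we obtain a wedge of spheres $W$ and a map $W\to X$ that is an isomorphism on $\pi_1$ and on the rational homology of the universal covers. Its homotopy fiber is $\Q$-acyclic, so $\cat_\Q X\le1$. If $h_\Q(X)=0$, then $\Q[\pi]\to\Q$ splits, so $\pi$ is finite and hence trivial. Also $H_*(X;\Q)$ is a retract of $H_*(E;\Q)$. So $W$ is a point in this case.
\end{proof}

The product formula of F\'elix, Halperin and Lemaire~\cite{FHL} now extends to arbitrary fundamental groups.

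\begin{cor}
For finite connected complexes, $h_\Q(X\times Y)=h_\Q(X)+h_\Q(Y)$. If both summands are at least $2$, then
\[
\cat_\Q(X\times Y)=\cat_\Q X+\cat_\Q Y.
\]
\end{cor}

\begin{proof}
Let $a=h_\Q(X)$ and $b=h_\Q(Y)$. The map $J_a(X)\times J_b(Y)\to X\times Y$ has category at most $a+b$, so it lifts to $J_{a+b}(X\times Y)$. The product of two homological sections then shows that $h_\Q(X\times Y)\le a+b$. Conversely, $\beta_X^a\times\beta_Y^b\ne0$ by the K\"unneth formula. By naturality, this class is the image of $\beta_{X\times Y}^{a+b}$ under a map of coefficients.
\end{proof}

The next theorem concerns the ordinary category. Its extreme cases are the inequality $\cat K(\pi,1)\le\cd\pi$ of Eilenberg and Ganea, and the theorem of Hess.

\begin{thm}\label{t:almost}
Suppose that $\pi_k(X)$ is a $\Q$-vector space for every $k\ge2$. Then, for every prime $\ell$,
\[
\max\{\cd_{\F_\ell}\pi,\,h_\Q(X)\}\le\cat X\le\max\{\cd\pi,\,h_\Q(X)\}.
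\]
In particular, the upper bound is attained if $\pi$ is free, or has torsion, or is the fundamental group of a closed aspherical manifold.
\end{thm}

\begin{proof}
The space $\wt X$ is $\F_\ell$-acyclic, so $H^k(\pi;A)=H^k(X;A)$ for every $\F_\ell[\pi]$-module $A$. Every class in $H^k(\pi;A)$ is an image of $\ber^k$ \cite[Section~3]{DR}. This gives the lower bound.

Let $n=\max\{\cd\pi,h_\Q(X)\}$ be finite. If $n\le1$, then $\pi$ is free \cite{St,Sw}. Rationalize the spheres of dimension at least $2$ in the wedge $W$ from the proof of Theorem~\ref{t:rational}. The result is homotopy equivalent to $X$, so $\cat X\le n$.

Let $n\ge2$, and let $J_n'\to X$ be the pullback of the $n$th Ganea fibration of $K(\pi,1)$. Its fiber is $F'=\pi^{*(n+1)}$. The maps $E_x\to\pi_0(E_x)$ induce $\rho:J_n\to J_n'$. Since $\cd\pi\le n$, obstruction theory gives a section over $K(\pi,1)$, which pulls back to a section $s'$ of $J'_n$. Let $J^0\to X$ be the homotopy pullback of $\rho$ along $s'$.

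The map $F\to F'$ has a right inverse, and it is an $\F_\ell$-homology equivalence of simply connected spaces for every $\ell$. So the fibers of $J^0\to X$ are simply connected and rational. We claim that there is a map $J_n\to J^0$ over $X$. Such a map factors through the fiberwise rationalization $\ov J$, which has a section by Theorem~\ref{t:main}. The composite $X\to\ov J\to J^0\to J_n$ then shows that $\cat X\le n$.

To prove the claim, we need $t:J_n\to J_n$ over $X$ with $\rho t\simeq s'q_n$ over $X$. The $(n-1)$st Ganea space of $K(\pi,1)$ is $\pi^{*n}/\pi$, of dimension $n-1$, and $F'$ is $(n-1)$-connected. So any two sections of the $n$th Ganea fibration over this space are homotopic. Hence $\rho$ and $s'q_n$ are homotopic over $X$ on $J_{n-1}$, and we may assume that they agree there.

By \eqref{e:push}, $J_n$ is obtained from $J_{n-1}$ by attaching a cone on $B_n$. So the two maps differ by an element of $[\Sigma B_n,F']$. Lift this element to $[\Sigma B_n,F]$, and use it to alter the identity of $J_n$ on the cone. The result is the required map $t$.
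\end{proof}

For finite complexes, Proposition~\ref{p:susp} also allows us to assemble local sections. For simply connected spaces, bounds for the category in terms of the localizations were given in \cite{Cor,CR}. Finiteness is essential, see~\cite{Ro}.

\begin{prop}\label{p:local}
Let $X$ be finite and $n\ge2$. If $\cat_{\Z_{(p)}}X\le n$ for every prime $p$, then $\cat X\le n$.
\end{prop}

\begin{proof}
We write $[1/m]$ for fiberwise $\Z[1/m]$-localization. Consider the squarefree $m$ for which $J_n[1/m]\to X$ has a section. Since $X$ is finite, a $p$-local section comes from such an $m$ that is prime to $p$. So it suffices to show that these $m$ are closed under greatest common divisors.

Let $ua$ and $ub$ be two of them, with $a$ and $b$ coprime. Put $L=J_n[1/u]$ and $L_m=L[1/m]$. Then $L$ is the homotopy pullback of $L_a\to L_{ab}\leftarrow L_b$. Fix a section $s$ of $L_a$.

\emph{Step 1: self-maps.} By Proposition~\ref{p:susp}, for each integer $c$ the map of degree $c$ of the suspension coordinate defines a self-map $\delta_c$ of $P_n$ over $J_{n-1}$, and hence of its localizations. A map $J_n\to L_a$ over $X$ is the same as a section of $P_n[1/ua]$ over $J_n$. The section given by $sq_n$ is homotopic to the base point section over the contractible space $E$. By \eqref{e:push}, it is therefore represented by a section $\ov s$ over $J_{n-1}$ that is trivialized over $B_n$.

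The section $\delta_c\ov s$ is again trivialized over $B_n$. So it defines a map $J_n\to L_a$, which extends to a map $t_c:L_a\to L_a$ over $X$. We also write $t_c$ for its localization on $L_{ab}$. On reduced chains $\delta_c$ is multiplication by $c$, and thus
\[
[t_c(y)]-[y]\simeq c\,([s(x)]-[y]).
\]
Hence $t_c$ acts on the reduced homology of the fibers as multiplication by $1-c$.

\emph{Step 2: clearing denominators.} We claim that for each section $s'$ of $L_b$ there is an $N$ such that the section $t_cs'$ of $L_{ab}$ lifts to $L_b$ whenever $a^N$ divides $c$.

The skeleton $X^{(2)}$ lifts to $J_n$, and up to homotopy $J_n$ is obtained from it by attaching cells of dimension at least $2$. For every finite subcomplex $K\supset X^{(2)}$, the map $K\to X$ is bijective on $\pi_1$ and onto on $\pi_2$. So it has simply connected homotopy fibers, and $L_b$ is the filtered colimit of the spaces $K[1/ub]$. As $X$ is finite, $s'$ factors through one of them. Up to homotopy, this $K$ is a union $K_1\cup_{K_0}K_2$ of finite complexes that map compatibly to $J_{n-1}$, $B_n$ and $E$.

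Over $J_{n-1}$, the family $P_n[1/ua]$ is the telescope of the self-map $\delta_a$ of $P_n[1/u]$. The restriction of $\ov s$ to the finite pair $(K_1,K_0)$ comes from some stage $N$ of this telescope. If $a^N$ divides $c$, then $\delta_c\ov s$ lifts to $P_n[1/u]$ over this pair. So the restriction of $t_c$ to $K$ lifts to $L$. Localizing this lift proves the claim.

\emph{Step 3.} Start with any section $s'_0$ of $L_b$. By Step~2 and the Chinese remainder theorem, we can choose inductively integers $c_j\equiv1\pmod b$ and sections $s'_{j+1}$ of $L_b$ that lift $t_{c_j}s_j'$. Form the telescopes of $L_a$ and of $L_{ab}$ along $t_{c_0},t_{c_1},\dots$. All the numbers $1-c_j$ are divisible by $b$. So the map between the telescopes is a homology equivalence on the simply connected fibers, and hence an equivalence. Since $X$ is finite, for large $j$ the image of $s_j'$ in $L_{ab}$ lifts to $L_a$. This gives a section of the homotopy pullback $L$.
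\end{proof}

Combining Proposition~\ref{p:local} with Theorem~\ref{t:main} for the rings $\Z_{(p)}$, we obtain an integral form of the Berstein--\v Svarc theorem in every codimension.

\begin{thm}\label{t:integral}
Let $X$ be a finite connected complex and $n\ge3$. Then $\cat X\le n$ if and only if $\beta_X^{n+1}=0$ over $\Z$ and $\cat_{\Z_{(p)}}X\le n$ for each prime $p$ with $2p<\dim X-n+3$.\qed
\end{thm}

For $\dim X\le n+1$ there are no such primes, and for $\dim X\le n+3$ there is at most the prime $2$.

\section{Applications to manifolds and maps of degree one}

All manifolds in this section are closed, connected and oriented. For them, $h_R$ can be computed with constant coefficients: it is the Toomer invariant of the fundamental class.

\begin{prop}\label{p:toomer}
Let $M$ be a manifold of dimension $d$. Then $h_R(M)\le n$ if and only if $[M]$ lies in the image of $H_d(J_n(M);R)\to H_d(M;R)$.
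\end{prop}

\begin{proof}
The cap product with $[M]$ is a natural isomorphism $H^0(M;\cN)\to H_d(M;\cN)$ for every family of complexes $\cN$. Indeed, only finitely many homology modules of $\cN$ affect either side, so this follows from Poincar\'e duality with local coefficients and the five lemma. Apply it to the map of families $C(F_x)\to R$. We have $H_d(M;C(F_x))=H_d(J_n(M);R)$, and $1\in H^0(M;R)$ corresponds to $[M]$. So $[M]$ lifts if and only if there is a homological section. Now use Proposition~\ref{p:homsec}.
\end{proof}

\begin{thm}\label{t:degree}
Let $f:M\to N$ be a map of degree $\pm1$ between manifolds of dimension $d$.

{\rm(i)} We have $\cat_\Q N\le\cat_\Q M$.

{\rm(ii)} Suppose that $\cat M\le n$, where $n\ge3$. Then $\cat_{\Z_{(p)}}N\le n$ for every prime $p$ with $2p\ge d-n+3$. If the same inequality holds for the remaining primes, then $\cat N\le n$.
\end{thm}

\begin{proof}
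The map $f$ is covered by maps $J_n(M)\to J_n(N)$. By Proposition~\ref{p:toomer}, $h_R(N)\le h_R(M)$ for every $R$. If $\pi_1(M)$ is free, then so is $\pi_1(N)$, by the theorem of Dranishnikov and Rudyak \cite[Section~5]{DR}. So (i) follows from Theorem~\ref{t:rational}. In (ii) we have $\beta_N^{n+1}=0$ over $\Z$, and Theorems~\ref{t:main} and~\ref{t:integral} apply.
\end{proof}

\begin{remarks}
1. By Proposition~\ref{p:toomer} and Theorem~\ref{t:rational}, $\cat_\Q M$ equals the rational Toomer invariant of $M$ whenever the latter is at least $2$ or $\pi_1(M)$ is free. For simply connected $M$ this is due to F\'elix, Halperin and Lemaire~\cite{FHL}. Newton~\cite{New} deduced from their result the simply connected case of Theorem~\ref{t:degree}(i).

2. If $\deg f$ is only assumed to be nonzero, the same proof gives $\cat_\Q N\le\max\{2,\cat_\Q M\}$. The covering $S^3\to\mathbb RP^3$ shows that the number $2$ is needed here.

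3. Theorem~\ref{t:degree} makes no assertion about $\cat_{\Z_{(p)}}N$ for the primes with $2p<d-n+3$. By Proposition~\ref{p:sharp}, at such primes the powers of $\beta$ no longer determine the category of a complex in general.
\end{remarks}

\end{document}
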